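\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Greg}{\Gamma_{\rm reg}}

\title{Smoothness of the free boundary for the heat equation\\
with a unilateral dynamical boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the dynamic thin obstacle problem for the heat equation.
We prove that the free boundary is of class $C^\infty$ in space and time near every point
where the solution leaves the obstacle with an order strictly between $1$ and $2$,
and that this order is determined by the speed of the free boundary.
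No monotonicity in time is assumed.
We also find the optimal regularity of solutions:
they are Lipschitz continuous in general, and of class $C^{1,1/2}$ in all variables in the monotone case.
\end{abstract}

\section{Introduction}
This paper is concerned with local solutions of the problem
\begin{equation}
\label{eq:P}
\left\{
\begin{array}{ll}
\partial_tu-\Delta u=f, & y>0,\vspace{4pt}\\
\min\{u-\psi,\ \partial_tu-\partial_yu\}=0,\qquad & y=0,
\end{array}
\right.
\end{equation}
where $u$ depends on $x\in\R^n$, $t\in\R$ and $y\ge0$, $n\ge1$, $\Delta:=\Delta_x+\partial_y^2$,
and the source $f$ and the obstacle $\psi=\psi(x,t)$ are given.
Problem \eqref{eq:P} is known as the dynamic thin obstacle problem.
Unilateral conditions of this kind go back to Duvaut and Lions \cite{DL}.
We ask how regular the solution and the free boundary are.

If $\partial_tu$ is removed from the boundary condition, \eqref{eq:P} becomes the parabolic Signorini problem,
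for which these questions were answered in \cite{DGPT,ACM,BSZ}.
For \eqref{eq:P} itself, Athanasopoulos, Caffarelli and Milakis \cite{ACM} proved,
under assumptions on the initial and lateral data, that $u$ is semiconvex
and that the positive part of $\partial_t(u-\psi)$ is continuous.
They expected that semiconvexity holds locally for general data,
and they left open the optimal regularity of $u$ and the regularity of the free boundary.
As far as we know, these problems have remained open.

More is known when the heat equation in \eqref{eq:P} is replaced by the Laplace equation,
which leads to the obstacle problem for $\partial_t+(-\Delta_x)^{1/2}$.
After the work of Caffarelli and Figalli \cite{CF},
the following theorem was obtained by Figalli, Ros-Oton and Serra \cite{FRS}.

\begin{theorem}[\cite{FRS}]
\label{T:FRS}
Let $\|\varphi\|_{C^4(\R^n)}<\infty$, and let $u$ solve
$\min\{u-\varphi,\partial_tu+(-\Delta_x)^{1/2}u\}=0$ in $\R^n\times(0,T)$ with $u(0)=\varphi$.
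Then $u$ is of class $C^{1,1/2}$ in $(x,t)$ for $t>0$.
At each free boundary point, $u-\varphi$ either vanishes with an exact order in $[3/2,2)$
or is $O(r^{2-\delta})$ at distance $r$ for every $\delta>0$.
The points of the first kind form a relatively open $C^{1,\alpha}$ hypersurface,
and the order there is $\frac32+\frac1\pi\arctan V$, where $V\ge0$ is the speed of the free boundary.
\end{theorem}

The solution in Theorem~\ref{T:FRS} is global in space and nondecreasing in time.
Higher regularity in nonlocal parabolic obstacle problems is studied in \cite{Ku,X}.
According to \cite{X}, the regular part of the free boundary need not be smooth in time in that setting.
We show that for \eqref{eq:P} it is smooth in all variables, for arbitrary local solutions.
Two features make this difficult. The equation and the boundary condition in \eqref{eq:P} have no common scaling,
and the order of vanishing changes from one free boundary point to the next.
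\vspace{5pt}

The following notation is used throughout.
We write $z=(x,t)$, denote by $D_r(z)$ the open ball in $\R^{n+1}$, and set $Q_r(z):=D_r(z)\times[0,r)$.
The centre is omitted if it is the origin.
We write $\|w\|_E:=\sup_E|w|$ and $w^b:=w|_{y=0}$. For $\eps\ge0$ let
$$
L_\eps:=\eps\partial_t-\Delta,\qquad Bw:=(\partial_tw-\partial_yw)^b.
$$
Suppose that $w$ is continuous up to $y=0$ and that $L_\eps w=F$ for $y>0$ in the sense of distributions.
Here and below, $F$ is continuous for $y>0$ and locally $O(y^{-a})$ for some $a<1$.
Then $Bw$ is defined as a distribution by
\begin{equation}
\label{eq:B}
\langle Bw,\phi\rangle:=-\int w^b\partial_t\phi\,dz
-\iint\big[w\,(\eps\partial_t+\Delta)(\phi\chi)+F\phi\chi\big]\,dz\,dy,
\end{equation}
where $\phi=\phi(z)$ is a test function and $\chi=\chi(y)$ is a cut-off function equal to $1$ near $0$.
The equation shows that a mollification of $w$ in $z$ is $C^2$ for $y>0$ and $C^1$ up to $y=0$.
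For such a function \eqref{eq:B} agrees with the classical expression, and $B$ commutes with this mollification.

\begin{definition}
A function $u\in C(Q_1)$ is called a solution of \eqref{eq:P} if $L_1u=f$ for $y>0$ and
\begin{equation}
\label{eq:BC}
u^b\ge\psi,\qquad Bu\ge0,\qquad Bu=0\quad\text{in }\{u^b>\psi\}.
\end{equation}
Its free boundary is $\Gamma:=D_1\cap\partial\{u^b>\psi\}$. The order of $z\in\Gamma$ and the regular set are
$$
\kappa(z):=\liminf_{r\to0}\frac{\log\|u^b-\psi\|_{D_r(z)}}{\log r},
\qquad
\Greg:=\{z\in\Gamma:1<\kappa(z)<2\}.
$$
\end{definition}

Our main result reads as follows. We write $x=(x',x_n)$ and $\xi=(x',t)\in\R^n$.

\begin{theorem}
\label{T:FB}
Let $f$ and $\psi$ be of class $C^\infty$, and let $u$ be a solution of \eqref{eq:P}.
Then $\Greg$ is relatively open in $\Gamma$.
Near each point of $\Greg$, after an orthogonal change of $x$, the following assertions hold.
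\begin{itemize}
\item[\rm(i)] $\{u^b>\psi\}=\{x_n>g(\xi)\}$ for some $g\in C^\infty$.
\item[\rm(ii)] The order at the point of $\Gamma$ above $\xi$ is
\begin{equation}
\label{eq:law}
\kappa(\xi)=\frac32+\frac1\pi\arctan V(\xi),\qquad V:=-\frac{\partial_tg}{\sqrt{1+|\nabla_{x'}g|^2}}.
\end{equation}
Moreover, there are $\alpha\in(0,1)$ and a positive function $a\in C^\alpha$ such that, uniformly in $\xi$,
\begin{equation}
\label{eq:exp}
u^b-\psi=a(\xi)\tau^{\kappa(\xi)}\big(1+O(\tau^\alpha)\big)\quad\text{as }\ \tau:=x_n-g(\xi)\downarrow0.
\end{equation}
\end{itemize}
\end{theorem}

The next theorem describes the regularity of $u$.
Assertion (i) confirms, for \eqref{eq:P}, the local semiconvexity expected in \cite{ACM}.
All H\"older norms refer to the Euclidean distance in $(x,t,y)$.

\begin{theorem}
\label{T:reg}
Let $u$ be a solution of \eqref{eq:P} and $K:=\|u\|_{Q_1}+\|f\|_{C^3(Q_1)}+\|\psi\|_{C^6(D_1)}$.
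There exists $C=C(n)$ with the following properties.
\begin{itemize}
\item[\rm(i)] $|\nabla_{z,y}u|\le CK$ and $D_z^2u\ge-CK$ in $Q_{3/4}$.
\item[\rm(ii)] If $u^b-\psi$ is nondecreasing in $t$, then $\|u\|_{C^{1,1/2}(Q_{1/4})}\le CK$.
\end{itemize}
\end{theorem}

Hence a free boundary point which is not regular has order $1$ or order at least $2$,
and the first possibility does not occur in the monotone case.
We do not study the size of the set of these points.
Our last theorem shows that both parts of Theorem~\ref{T:reg} are optimal
and that every order in $[1,2)$ occurs.

\begin{theorem}
\label{T:ex}
Let $\psi\equiv0$. There is a solution of \eqref{eq:P} with $f\equiv0$ and $u^b=(-t)_+$.
For every $V\in\R$ there are a smooth $f$ and a solution of \eqref{eq:P}
such that $\Gamma=D_1\cap\{x_n+Vt=0\}$ and $\kappa\equiv\frac32+\frac1\pi\arctan V$.
This solution is stationary if $V=0$.
\end{theorem}

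We dilate $x$, $t$ and $y$ by the same factor. This preserves \eqref{eq:BC} and turns $L_1$ into $L_\eps$,
so a blow-up is a singular limit $\eps\to0$ (see \cite{FIK} for this limit in the linear problem).
We therefore need estimates that are uniform in $\eps$.
As in \cite{CRS,FRS}, we then classify convex blow-ups and use a boundary Harnack inequality
to reach $C^{1,\alpha}$ regularity.
Since our solutions are not monotone, the classification requires a different argument.
To pass from $C^{1,\alpha}$ to $C^\infty$,
we approximate $u$ by solutions of linear problems posed along mollifications of the free boundary.

The paper is arranged in the following way.
Section~2 contains the uniform estimates and the proof of Theorem~\ref{T:reg}~(i).
Section~3 treats the case $\eps=0$, and Section~4 contains the blow-up analysis.
Theorem~\ref{T:FB}, Theorem~\ref{T:reg}~(ii) and Theorem~\ref{T:ex} are proved in Sections~5, 6 and~7.

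\section{Preliminaries}
Since $B(\psi+y\partial_t\psi)=0$, the function $v:=u-\psi-y\partial_t\psi$ solves \eqref{eq:P}
with zero obstacle and with a source whose $C^3$ norm is at most $CK$.
From now on $\psi\equiv0$, and $\mathcal S$ denotes the set of solutions $v$ with $\|v\|_{Q_1}+\|f\|_{C^3(Q_1)}\le1$.
We often use three simple facts.
\begin{itemize}
\item If $L_\eps w=F$, then $\tilde w:=w(z_0+r\,\cdot,r\,\cdot)$ satisfies $L_{\eps r}\tilde w=r^2F(z_0+r\,\cdot,r\,\cdot)$,
and $B\tilde w$ is $r$ times the dilation of $Bw$.
\item By \eqref{eq:B}, conditions \eqref{eq:BC} are stable under locally uniform convergence of $w$ and $F$ and convergence of $\eps$.
\item If $v$ and $\tilde v$ satisfy \eqref{eq:BC}, then
\begin{equation}
\label{eq:diff}
B(v-\tilde v)\le0\quad\text{in }\{v^b>\tilde v^b\}.
\end{equation}
\end{itemize}

We need two barriers. For $\beta\in(0,1)$ and a large constant $A_\beta$, the function
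$$
\Phi_\beta:=\big(|x|^2+(y+1)^2\big)^{\beta/2}+A_\beta(y+1)^\beta
$$
satisfies $-\Delta\Phi_\beta\ge(y+1)^{\beta-2}$ and $|\partial_y\Phi_\beta|\le\Phi_\beta$ for $y\ge0$.
Next, let $\vartheta:=1/(4n+12)$ and
$$
P(z,y):=|x|^2+(t+y)^2-(n+3)y^2.
$$
For $\eps\in[0,1]$, $|z|\le1$ and $0\le y\le\vartheta$ we have
\begin{equation}
\label{eq:barrier}
\begin{gathered}
L_\eps P\ge2,\qquad BP=0,\qquad P^b=|z|^2,\\
P\ge-\tfrac14,\qquad P(0,y)\le0,\qquad P\ge\tfrac34\ \text{ if }|z|=1.
\end{gathered}
\end{equation}

\begin{lemma}
\label{L:max}
Let $\eps\ge0$ and $T\in\R$. Let $O$ be a bounded, relatively open subset of $\{y\ge0\}$ with relative boundary $\partial O$.
Assume that $w\in C(\overline O)$ satisfies $L_\eps w\le0$ and $Bw\le0$ wherever $w>0$ and $t<T$.
If $w\le0$ on $\partial O\cap\{t<T\}$, then $w\le0$ in $O\cap\{t<T\}$.
The same holds for $O=\{y\ge0,\ t>T_0\}$ if $w\le C(1+|x|+y)^\beta$ for $T_0<t<T$ and some $\beta<1$.
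\end{lemma}

\begin{proof}
Otherwise, for small $\delta>0$, the function $\tilde w:=w-\delta\big((T-t)^{-1}+\sup_Oy^2-y^2\big)$
attains a positive maximum on a compact subset of $O\cap\{t<T\}\cap\{w>0\}$.
A mollification of $\tilde w$ in $z$ has a local maximum nearby, and $L_\eps$ and $B$ applied to it are negative there.
This is impossible, since at a local maximum $L_\eps\ge0$ if $y>0$, and $B\ge0$ if $y=0$.
For the last assertion we subtract $\delta e^t\Phi_{\beta'}$ with $\max\{\beta,0\}<\beta'<1$ and let $\delta\to0$.
\end{proof}

In the remaining lemmata of this section $\eps\in[0,1]$, and the constants do not depend on $\eps$.
The radii may be replaced by any other nested radii, at the cost of changing the constants.
The next lemma is in the spirit of Domar's bound for subharmonic functions \cite{Do}.

\begin{lemma}
\label{L:domar}
Let $m\ge1$ and $w\in C(Q_1)$. Assume that $L_\eps w\le A$ and $w\le Ay^{-m}$ for $y>0$, and that $Bw\le0$ in $\{w^b>0\}$.
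Then $w\le C(n,m)A$ in $Q_{1/2}$. This remains true if all sets are intersected with $\{t<T\}$.
\end{lemma}

\begin{proof}
Let $S(\rho):=\sup_{Q_\rho}w_+$, $\rho+r<1$ and $(z_0,y_0)\in Q_\rho$.
If $y_0\ge\vartheta r$, then $w(z_0,y_0)\le A(\vartheta r)^{-m}$.
On the other hand, \eqref{eq:barrier} and Lemma~\ref{L:max} give
$$
w\le\big(S(\rho+r)+A\big)\Big[P\Big(\frac{z-z_0}r,\frac yr\Big)+\frac14\Big]+A(\vartheta r)^{-m}
\quad\text{in }D_r(z_0)\times[0,\vartheta r).
$$
Hence $S(\rho)\le\frac14S(\rho+r)+CAr^{-m}$.
We iterate this from $\rho=1/2$ with steps $r_j=c2^{-j/m}$, where $\sum_jr_j=1/4$, and obtain the assertion.
\end{proof}

\begin{lemma}
\label{L:sign}
Let $w_k\to w$ uniformly in $Q_2$, where $w<0$ for $y>0$.
Assume that $L_{\eps_k}w_k\le o(1)$ and that $Bw_k\le0$ in $\{w_k^b>0\}$.
Then $w_k^b\le0$ in $D_{1/2}$ for large $k$.
\end{lemma}

\begin{proof}
Choose $\lambda>0$ such that $w\le-\lambda$ on $D_{3/2}\times\{\vartheta\}$.
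For large $k$ and every $z_0\in D_{1/2}$, \eqref{eq:barrier} and Lemma~\ref{L:max} give
$w_k\le\lambda P(z-z_0,y)$ in $D_1(z_0)\times[0,\vartheta)$. Thus $w_k^b(z_0)\le0$.
\end{proof}

\begin{lemma}
\label{L:int}
Let $L_\eps w=F$ in $Q_1\cap\{y>0\}$ and $Bw=0$ in $D_1$. Set $A:=\|w\|_{Q_1}+\|F\|_{C^2(Q_1)}$. Then
$$
\|\nabla_xw\|_{Q_{1/2}}+\|D_x^2w\|_{Q_{1/2}}\le CA,\qquad [w^b]_{C^{1/2}(D_{1/2})}\le CA.
$$
The first estimate remains true if all sets are intersected with $\{t<T\}$.
\end{lemma}

\begin{proof}
Interior estimates on backward cylinders of radius $cy$ and height $\eps c^2y^2$ give $|\nabla_xw|\le CA/y$ in $Q_{7/8}$.
Lemma~\ref{L:domar}, applied to the difference quotients of $\pm w$ in $x$, yields the bound on $\nabla_xw$.
Applying this bound to the difference quotients, we obtain the bound on $D_x^2w$.

For the second estimate we may assume that $w$ has been mollified in $z$.
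Let $\chi_\ell(y):=\chi(y/\ell)$, where $\chi\in C_c^\infty([0,1/2))$ equals $1$ near $0$ and $0<\ell\le1$.
For fixed $x$ we have
$$
\frac d{dt}\Big(w^b+\eps\int w\chi_\ell\,dy\Big)=\int\big(w\chi_\ell''+(\Delta_xw+F)\chi_\ell\big)\,dy=O(A/\ell).
$$
Hence $|w^b(x,t)-w^b(x,t')|\le CA(\ell+|t-t'|/\ell)$, and we choose $\ell=|t-t'|^{1/2}$.
\end{proof}

\begin{lemma}
\label{L:lip}
Assume that $|v|\le A$, $|L_\eps v|\le A$, $D_z^2v\ge-A$ in $Q_2$, and $Bv\ge0$ in $D_2$.
Then $|\nabla_{z,y}v|\le CA$ in $Q_1$.
\end{lemma}

\begin{proof}
We mollify in $z$. Semiconvexity gives $|\nabla_zv|\le CA$ in $Q_{3/2}$.
It follows that $\partial_y^2v=\eps\partial_tv-\Delta_xv-L_\eps v\le CA$ there,
and that $\partial_yv\le\partial_tv\le CA$ on $y=0$. Thus $\partial_yv\le CA$.
Furthermore, $\partial_yv(z,y)\ge2\big(v(z,y+\frac12)-v(z,y)\big)-CA\ge-CA$ in $Q_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:reg}~(i)]
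Let $v\in\mathcal S$. For small $h\in\R^{n+1}$ set
$$
w(z,y):=|h|^{-2}\big(2v(z,y)-v(z+h,y)-v(z-h,y)\big).
$$
Then $L_1w\le C$, and $w\le Cy^{-4}$ in $Q_{15/16}$ by interior estimates for the heat equation.
If $w^b(z)>0$, then $v^b(z)>0$. Hence $Bw\le0$ in $\{w^b>0\}$.
By Lemma~\ref{L:domar} we have $w\le C$ in $Q_{7/8}$, and Lemma~\ref{L:lip} completes the proof.
\end{proof}

\section{The limit problem}
For $\nu=(e,V)\in\mathbb S^{n-1}\times\R$ we write
$$
s:=\nu\cdot z=e\cdot x+Vt,\qquad s+iy=\varrho\,{\rm e}^{i\theta}\quad(0\le\theta\le\pi),\qquad
\gamma:=\frac12+\frac1\pi\arctan V.
$$
The function $\Psi_\sigma:=\varrho^\sigma\sin\sigma(\pi-\theta)$ satisfies $L_0\Psi_\sigma=0$, its trace vanishes for $s\le0$, and
\begin{equation}
\label{eq:BPsi}
B\Psi_\sigma=\sigma s^{\sigma-1}(V\sin\sigma\pi+\cos\sigma\pi)\quad\text{for }s>0.
\end{equation}
Since $\cot\gamma\pi=-V$, this is positive for $0<\sigma<\gamma$, negative for $\gamma<\sigma<1$,
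and zero for $\sigma\in\{\gamma,1+\gamma\}$. Set
$$
W_\nu:=\frac{\Psi_\gamma}{\sin\gamma\pi},\qquad U_\nu:=-\frac{\Psi_{1+\gamma}}{\sin\gamma\pi}.
$$
Then $W_\nu^b=s_+^\gamma$, $U_\nu^b=s_+^{1+\gamma}$, and $\partial_sU_\nu=(1+\gamma)W_\nu>0$ for $y>0$.
Also $BU_\nu=-\partial_yU_\nu>0$ for $s<0$.
The functions $U_\nu$ are the travelling waves of \cite{CF}, now with speeds of both signs.

We call $w\in C(\{y\ge0\})$ a \emph{$\nu$-solution} if $L_0w=0$, $w^b=0$ in $\{s\le0\}$ and $Bw=0$ in $\{s>0\}$.
Fix $\nu$ and put $\sigma:=\gamma/2$. Let $w_k\in C(Q_{R_k})$ and $L_{\eps_k}w_k=F_k$,
where $R_k\to\infty$ and $\eps_k\to0$. We say that $(w_k)$ satisfies (H) if the following two conditions hold.
\begin{itemize}
\item[$({\rm H_1})$] $y^{1-\sigma}F_k\to0$ uniformly on bounded sets,
and $F_k\to0$ in $C^2$ on compact subsets of $\{y\ge0,\ \varrho>0\}$.
\item[$({\rm H_2})$] There are closed sets $\Lambda_k\subset\R^{n+1}$ such that $Bw_k=0$ outside $\Lambda_k$
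and $\|w_k^b\|_{\Lambda_k\cap D_R}\to0$ for every $R$.
Each compact subset of $\{s<0\}$ lies in $\Lambda_k$ for large $k$,
and each compact subset of $\{s>0\}$ is disjoint from $\Lambda_k$ for large $k$.
\end{itemize}

\begin{lemma}
\label{L:edge}
Assume {\rm(H)} and $\|w_k\|_{Q_{R+1}}\le A$. Then, for every $\delta>0$, we have
$|w_k|\le C(\nu)A\varrho^\sigma+\delta$ in $Q_R$ for large $k$.
\end{lemma}

\begin{proof}
Let $\Psi(s,y):=\varrho^\sigma\sin\sigma'(\pi+\delta_0-\theta)$.
If $\sigma'-\sigma$ and $\delta_0$ are positive and small, then by \eqref{eq:BPsi}
$$
\Psi\ge c\varrho^\sigma,\qquad-\Delta\Psi\ge c\varrho^{\sigma-2},\qquad B\Psi\ge cs^{\sigma-1}\ \text{ for }s>0.
$$
Let $z_0\in D_R$ with $\nu\cdot z_0=0$, and let $\delta'\in(0,1)$. In $Q_1(z_0)$ consider
$$
Z:=CA\big(\Psi(s+\delta',y)+\lambda|z-z_0|^2\big)+\delta'(2-y^{1+\sigma}).
$$
We choose first $\lambda$ small and then $C$ large, depending only on $\nu$.
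For large $k$ we have $L_{\eps_k}Z\ge|F_k|$, $BZ\ge0$ for $s>-\delta'$, and $Z\ge A$ on $\partial Q_1(z_0)$.
By $({\rm H_2})$, a point with $|w_k^b|>Z^b\ge\delta'$ lies outside $\Lambda_k$ and satisfies $s>-\delta'/2$.
Thus Lemma~\ref{L:max} gives $|w_k|\le Z$.
We take for $z_0$ the projection of $z$ onto $\{s=0\}$ and choose $\delta'$ small.
This proves the assertion for $\varrho<1$, and it is trivial for $\varrho\ge1$.
\end{proof}

\begin{lemma}
\label{L:liou}
Let $w$ be a $\nu$-solution with $\|w\|_{Q_R}\le CR^\beta$ for $R\ge1$.
\begin{itemize}
\item[\rm(i)] If $\beta<2$ and $w$ depends only on $(s,y)$, then $w$ is a linear combination of $W_\nu$ and $U_\nu$.
\item[\rm(ii)] If $\beta<1$, then $w$ is a multiple of $W_\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma~\ref{L:edge} applies to the constant sequence $w$, so $w=O(\varrho^\sigma)$ on bounded sets.

We prove (i). By Lemma~\ref{L:int} for $s>0$, and by odd reflection for $s<0$,
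the function $\partial_s^2w=-\partial_y^2w$ is locally bounded in $\{y\ge0,\ \varrho>0\}$.
Hence $w$ is $C^1$ there. Scaling gives $|\nabla w|\le C\varrho^{\sigma-1}$ for $\varrho\le1$
and $|\nabla w|\le C\varrho^{\beta-1}$ for $\varrho\ge1$.
The quotient $(\partial_sw-i\partial_yw)/(\partial_sW_\nu-i\partial_yW_\nu)$ is holomorphic in $s+iy$.
It is real for $y=0$, $s\ne0$, because $w$ and $W_\nu$ satisfy the same boundary conditions.
By reflection it extends to $\mathbb C\setminus\{0\}$.
It is $O(\varrho^{\sigma-\gamma})$ at $0$ and $O(\varrho^{\beta-\gamma})$ at infinity,
so it is a real polynomial of degree at most one. This implies (i).

We prove (ii). Lemmata~\ref{L:int} and \ref{L:edge}, together with scaling, give
\begin{equation}
\label{eq:hol}
[w^b]_{C^\sigma(D_R)}\le CR^{-\sigma}\|w\|_{Q_{4R}}.
\end{equation}
Let $\nu\cdot h=0$ and $\delta_hw:=w(\cdot+h,\cdot)-w$.
This is a $\nu$-solution of sublinear growth, so for each $t$ it is the Poisson integral of its trace.
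By \eqref{eq:hol} its growth exponent is at most $\max\{\beta-\sigma,0\}$.
After finitely many repetitions we reach a bounded $\nu$-solution $\delta_h^mw$, which vanishes by \eqref{eq:hol}.
Thus $j\mapsto w(z+jh,y)$ is a polynomial on $\mathbb Z$. It has sublinear growth, so it is constant.
Therefore $w$ depends only on $(s,y)$, and (i) applies.
\end{proof}

\begin{lemma}
\label{L:comp}
Assume {\rm(H)} and $\limsup_k\|w_k\|_{Q_R}\le CR^\beta$ for $R\ge1$, where $0<\beta<1$.
Then a subsequence of $(w_k)$ converges locally uniformly in $\{y\ge0\}$ to a multiple of $W_\nu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:int} in $\{s>0\}$, Lemma~\ref{L:edge} and $({\rm H_2})$,
a subsequence of the traces converges locally uniformly to a continuous function $w^b$ which vanishes in $\{s\le0\}$.
Let $w$ be the Poisson integral of $w^b$ at each time.
Fix $t_0\in\R$, $\delta>0$ and $\beta'\in(\beta,1)$.
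In $\{|x|+y<R,\ |t-t_0|<1\}$ we compare $\pm(w_k-w|_{t=t_0})$ with
$$
Z:=\delta\Phi_{\beta'}+A(t-t_0)^2+\delta_k(R^{1+\sigma}-y^{1+\sigma}).
$$
We choose $R$ large, then $A$ large, and then $\delta_k\to0$ according to $({\rm H_1})$.
For large $k$ we have $|w_k-w|_{t=t_0}|\le Z$ on the whole boundary, including $y=0$.
Since $\eps_kA\to0$, we also have $L_{\eps_k}Z\ge|F_k|$. Hence the inequality holds in the interior.
As $t_0$ and $\delta$ are arbitrary, $w_k\to w$ locally uniformly.
By \eqref{eq:B} the limit is a $\nu$-solution, and Lemma~\ref{L:liou}~(ii) applies.
\end{proof}

We call $U\in C(\{y\ge0\})$ a \emph{global solution} if $U\not\equiv0$, $U(0,0)=0$, $L_0U=0$,
$U$ satisfies \eqref{eq:BC} on $\R^{n+1}$, $U$ is convex in $z$ for each $y\ge0$,
and $\|U\|_{Q_R}\le CR^\mu$ for $R\ge1$ with some $\mu\in(1,2)$.

\begin{proposition}
\label{P:class}
Every global solution has one of the forms
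$$
cU_\nu(z-z_0,y)\ \text{ with }\nu\cdot z_0\ge0,\qquad c\big((t_0-t)_+-y\big)\ \text{ with }t_0\in[-\infty,0],
$$
where $c>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:lip} we have $|\nabla U|\le CR^{\mu-1}$ in $Q_R$ for $R\ge1$.
Hence $BU$ is a locally bounded function.
Moreover, for $h\in\R^{n+1}$, the difference $\delta_hU$ has sublinear growth
and is the Poisson integral of its trace at each time.

\emph{Step 1.} We record three facts about a global solution $U$.

(a) \emph{If $\delta_hU=0$ for $t\le T$, then $\delta_hU\equiv0$.}
This follows from \eqref{eq:diff} and Lemma~\ref{L:max}.

(b) \emph{If $BU=0$ for $t<T$, then $U$ is independent of $x$.}
Indeed, Lemma~\ref{L:int} gives $|D_x^2U|\le CR^{\mu-2}$ in $Q_R\cap\{t<T\}$.
Thus, for $t<T$, the nonnegative function $U^b$ is affine, hence constant, in $x$. Now we use (a).

(c) \emph{If $U$ is independent of $x$, then it has the second form.}
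In this case $U=a(t)-c(t)y$. The function $c$ is concave and has sublinear growth, so it is constant.
We have $a\ge0$, $a(0)=0$, $a'\ge-c$, and $a'=-c$ in $\{a>0\}$.
If $c\le0$, these conditions give $a=0$ for $t\le0$, then $c=0$, and finally $U\equiv0$.
Thus $c>0$, and the convex function $a$ equals $c(t_0-t)_+$.

By (b) and (c), $BU\not\equiv0$ for every global solution.

\emph{Step 2.} The set $\Lambda:=\{U^b=0\}$ is closed and convex, and it contains $0$.
We show that its recession cone $\mathcal C:=\bigcap_{R>0}R^{-1}\Lambda$ is a half-space or $\R^{n+1}$.

Take $\mu'\in(\mu,2)$, and let $R_k$ maximize $R^{-\mu'}\|U\|_{Q_R}$ over $R\ge k$.
By Lemma~\ref{L:lip}, a subsequence of $U(R_k\,\cdot)/\|U\|_{Q_{R_k}}$ converges to a global solution $\tilde U$.
Its trace vanishes on $\mathcal C$, and $B\tilde U$ is supported in $\mathcal C$.
Since $B\tilde U$ is a nonzero locally bounded function, $\mathcal C$ has interior points.

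Let $h\in\partial\mathcal C$, and suppose that $\mathcal C$ has a supporting hyperplane at $h$ other than $\{t=0\}$.
Then $\mathcal C\subset\{s\le0\}$ and $\nu\cdot h=0$ for some $\nu=(e,V)$. Set $w:=-\delta_h\tilde U$.
The convex function $\tilde U^b$ vanishes on the ray through $h$, so $w^b\ge0$ and therefore $w\ge0$.
Furthermore, $Bw=0$ in $\{s>0\}$.

We claim that $w=0$ at $t=0$. Otherwise $w>0$ for $y>0$ and $|t|\le r$, with some $r>0$.
Take $\sigma_1\in(\gamma,1)$, then $A$ large and $\lambda>0$ small.
By \eqref{eq:barrier}, \eqref{eq:BPsi} and Lemma~\ref{L:max},
$$
w\ge\lambda\big(\Psi_{\sigma_1}-AP(z/r,y/r)\big)\quad\text{in }D_r\times[0,\vartheta r).
$$
At $x=\tau e$, $t=y=0$, this gives $w\ge c\tau^{\sigma_1}$ for small $\tau>0$.
This contradicts $w^b\le\tilde U^b\le C|z|$, and the claim follows.

Next, let $t_1<0$. Choose $0\le\phi\in C_c^\infty(\R^n)$, $\phi\not\equiv0$,
such that $s>0$ on $\operatorname{supp}\phi\times[t_1,0]$.
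We have $(-\Delta_x)^{1/2}\phi<0$ wherever $\phi=0$.
Hence $\phi_A:=A\phi-(-\Delta_x)^{1/2}\phi$ is positive in $\R^n$ for large $A$.
Since $Bw=\partial_tw^b+(-\Delta_x)^{1/2}w^b$, we obtain
$$
\frac d{dt}\Big({\rm e}^{At}\int w^b\phi\,dx\Big)={\rm e}^{At}\int w^b\phi_A\,dx\ge0,\qquad t_1<t<0.
$$
The quantity in parentheses is nonnegative and vanishes at $t=0$.
It follows that $w=0$ for $t\le0$, and $w\equiv0$ by (a).
Thus the nonempty set $\operatorname{supp}B\tilde U\subset\mathcal C$ is invariant under translation by $-h$.
This implies $-h\in\mathcal C$.

We have shown that $\partial\mathcal C$ lies in the subspace $\mathcal C\cap(-\mathcal C)$,
except possibly for points at which $\{t=0\}$ is a supporting hyperplane.
This subspace is contained in every supporting hyperplane.
Hence $\partial\mathcal C$ lies in a hyperplane, and the assertion of Step~2 follows.

\emph{Step 3.} By Step 2, $\Lambda$ is a half-space or $\R^{n+1}$.
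If $\Lambda\supset\{t\le T\}$ or $\Lambda=\{t\ge T\}$ for some $T$,
then $U$ is independent of $x$ by (a) or (b), and (c) applies.
Otherwise $\Lambda=\{s\le0\}$ for some $\nu$, after a translation.
If $\nu\cdot h=0$, then $\delta_hU$ is a multiple of $W_\nu$ by Lemma~\ref{L:liou}~(ii).
Since $W_\nu$ is not locally Lipschitz continuous, $\delta_hU=0$.
For the same reason, Lemma~\ref{L:liou}~(i) now gives $U=cU_\nu$.
\end{proof}

\section{Blow-up analysis}
Let $v\in\mathcal S$, $z\in\Gamma\cap D_{2/3}$ and $r>0$. Set
$$
M(z,r):=\|v\|_{Q_r(z)\cap Q_{3/4}}>0,\qquad v_{z,r}:=\frac{v(z+r\,\cdot,r\,\cdot)}{M(z,r)}.
$$
Let $\mu\in(1,2)$ and $A\ge1$. We call the triple $(v,z,r)$ \emph{$(\mu,A)$-good} if
$$
r^\mu\le AM(z,r)\qquad\text{and}\qquad M(z,2^jr)\le A2^{j\mu}M(z,r)\quad\text{for }j=0,1,\dots.
$$
A \emph{good sequence} is a sequence $v_k=(v^k)_{z_k,r_k}$, where $r_k\to0$
and the triples $(v^k,z_k,r_k)$ are good with the same $\mu$ and $A$.
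We denote the free boundary of $v_k$ by $\Gamma_k$.
The proof of monotonicity in the next lemma is a version of a classical argument (see \cite{ACS}).

\begin{lemma}
\label{L:blow}
Every good sequence has a subsequence which converges locally uniformly to $cU_\nu$ for some $\nu$,
or to $c((-t)_+-y)$, where $c>0$. In the first case $\nabla_zv_k\to c\nabla_zU_\nu$ in $L^\infty_{\rm loc}(\{y\ge0\})$.
Moreover, given $R>0$ and a compact set of unit vectors $\omega$ with $\omega\cdot\nu>0$, we have for large $k$
\begin{equation}
\label{eq:mono}
\partial_\omega v_k^b\ge0\quad\text{in }D_R.
\end{equation}
\end{lemma}

\begin{proof}
Since $r_k^2/M(z_k,r_k)\to0$, we have $L_{r_k}v_k\to0$ in $C^3_{\rm loc}$,
and $D_z^2v_k\ge-o(1)$ by Theorem~\ref{T:reg}~(i).
By Lemma~\ref{L:lip}, a subsequence converges to a global solution $U$, and we apply Proposition~\ref{P:class}.
If $\nu\cdot z_0>0$ or $t_0<0$, then $U<0$ for $y>0$ near the origin.
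Lemma~\ref{L:sign} would then give $v_k^b=0$ near $0$, contrary to $0\in\Gamma_k$. This proves the first assertion.

The gradients converge because $v_k$ is semiconvex in $z$ and $\nabla_zU_\nu$ is continuous.
Let $\omega_k\to\omega$ with $\omega\cdot\nu>0$, and let $\tau_k\in(0,1]$ converge.
Then $\tau_k^{-1}(v_k-v_k(\cdot+\tau_k\omega_k,\cdot))$ converges locally uniformly to a function which is negative for $y>0$.
By \eqref{eq:diff} and Lemma~\ref{L:sign}, its trace is nonpositive in $D_R$ for large $k$. This proves \eqref{eq:mono}.
\end{proof}

Since $0\in\Gamma_k$, \eqref{eq:mono} shows that the sets $\{v_k^b=0\}$ converge to $\{s\le0\}$ as in $({\rm H_2})$.
If $e=e_n$, it also shows that $\{v_k^b>0\}=\{x_n>g_k(\xi)\}$ in any given ball for large $k$,
where the Lipschitz constant of $g_k+Vt$ tends to zero.

\begin{proposition}
\label{P:exp}
Let $(v_k)$ be a good sequence with $z_k\in D_{1/2}$ and $v_k\to cU_\nu$, where $\nu=(e_n,V)$. Let $R>0$.
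Then there are $\alpha\in(0,1)$ and $C>0$ such that the following holds for large $k$.
The set $\Gamma_k\cap D_R$ is a $C^{1,\alpha}$ graph with normal $\nu(z)\in\mathbb S^{n-1}\times\R$ pointing into $\{v_k^b>0\}$.
If $\gamma(z)$ is the exponent associated with $\nu(z)$, then
\begin{align}
\label{eq:E1}
&\|\partial_{x_n}v_k-b(z)W_{\nu(z)}(\cdot-z,\cdot)\|_{Q_\rho(z)}\le C\rho^{\gamma(z)+\alpha},\\
\label{eq:E2}
&\|v_k\|_{Q_\rho(z)}\le C\rho^{1+\gamma(z)},
\end{align}
for $z\in\Gamma_k\cap D_R$ and $0<\rho\le1$, where $b\in C^\alpha$ and $C^{-1}\le b\le C$.
\end{proposition}

\begin{proof}
Set $\alpha_1:=(1-\gamma)/4$ and $\alpha:=\alpha_1\gamma/8$.
Each step below is proved for arbitrary $R$ and large $k$, uniformly in $z\in\Gamma_k\cap D_R$.
We write $\|\cdot\|_\rho:=\|\cdot\|_{Q_\rho(z)}$.

\emph{Step 1.} We show that
\begin{equation}
\label{eq:unif}
\frac{v_k(z+\rho\,\cdot,\rho\,\cdot)}{\|v_k\|_\rho}\to cU_\nu\quad\text{as }k\to\infty,\ \text{ uniformly in $z$ and }\rho\in(0,1].
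\end{equation}
Increasing $\mu$, we may assume that $\mu>1+\gamma$.
Call $(z,\rho)$ good if $(v^k,z_k+r_kz,r_k\rho)$ is $(\mu,A')$-good.
Since $\|v_k\|_1$ is bounded below, we can fix $A'$ such that all pairs $(z,1)$ are good.
By \eqref{eq:mono}, the trace of any limit along good pairs is nondecreasing in every direction $\omega$ with $\omega\cdot\nu>0$.
By Lemma~\ref{L:blow} this limit is $cU_\nu$.
Hence, for large $k$, every good pair satisfies $\|v_k\|_\rho\le2^\mu\|v_k\|_{\rho/2}$,
and this inequality implies that $(z,\rho/2)$ is good.
By induction all pairs $(z,2^{-j})$ are good.
Then all pairs $(z,\rho)$ are good with a larger constant, and \eqref{eq:unif} follows.

Let $p:=\partial_{x_n}v_k$. By Lemma~\ref{L:blow}, the $z$-gradients in \eqref{eq:unif} converge as well. Therefore
\begin{equation}
\label{eq:p1}
\frac{p(z+\rho\,\cdot,\rho\,\cdot)}{\|p\|_\rho}\to\frac{W_\nu}{\|W_\nu\|_{Q_1}}\quad\text{uniformly in $z$ and $\rho$},
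\qquad C^{-1}\le\|p\|_1\le C,
\end{equation}
and
\begin{equation}
\label{eq:p2}
\rho^{-1}\|v_k\|_\rho+\|\nabla_zv_k\|_\rho\le C\|p\|_\rho.
\end{equation}
By \eqref{eq:p1}, $\|p\|_{\rho/2}/\|p\|_\rho\to2^{-\gamma}$ uniformly. Thus
\begin{equation}
\label{eq:p3}
C^{-1}(\rho/\rho')^{\gamma+\alpha}\le\|p\|_\rho/\|p\|_{\rho'}\le C(\rho/\rho')^{\gamma-\alpha},\qquad0<\rho\le\rho'\le1.
\end{equation}
In particular, $\nabla_zv_k$ tends to zero at $\Gamma_k$.
Away from $\Gamma_k$, the difference quotients of $v_k$ in $z$ are bounded,
and their traces are equicontinuous by Lemma~\ref{L:int}.
By boundary continuity for the heat equation, $\nabla_zv_k$ is therefore continuous up to $y=0$.
Its trace vanishes in $\{v_k^b=0\}$, and $B\nabla_zv_k=0$ in $\{v_k^b>0\}$.

\emph{Step 2.} We prove an approximation principle by the blow-up method of \cite{RS}.
Let $\gamma+\alpha<\beta<1$.
Let $p$ and $q$ be uniformly bounded continuous functions in $Q_1(z)$, which may depend on $k$ and $z$.
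Assume that $p$ satisfies \eqref{eq:p1}, and hence \eqref{eq:p3}. Assume also:
\begin{itemize}
\item[$(*)$] for every choice of centres $z=z(k)$, radii $\rho_k\to0$ and numbers $b_k$
with $|b_k|\,\|p\|_{\rho_k}\le2\|q\|_{\rho_k}$, the sequence
$\rho_k^{-\beta}(q-b_kp)(z+\rho_k\,\cdot,\rho_k\,\cdot)$ satisfies (H).
\end{itemize}
We claim that, for large $k$, there is $b=b(z)$ such that
\begin{equation}
\label{eq:camp}
|b|\le C,\qquad\|q-bp\|_\rho\le C\rho^\beta\quad\text{for }0<\rho\le1.
\end{equation}

Let $E(\rho):=\min_{b\in\R}\|q-bp\|_\rho$, and let $b_\rho$ be a minimizer. Then
\begin{equation}
\label{eq:dyad}
|b_\rho|\,\|p\|_\rho\le2\|q\|_\rho,\qquad|b_{2\rho}-b_\rho|\,\|p\|_\rho\le2E(2\rho).
\end{equation}
Suppose that $\rho^{-\beta}E(\rho)$ is not uniformly bounded for large $k$.
Then, along a subsequence, there are centres $z(k)$ and numbers $N_k\to\infty$
such that $E(\rho)\ge N_k\rho^\beta$ for some dyadic $\rho\le1$. Let $\rho_k$ be the largest such radius.
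Then $\rho_k\to0$, and $E(2^j\rho_k)\le2^{j\beta}E(\rho_k)$ whenever $j\ge0$ and $2^j\rho_k\le1$. Set
$$
w_k:=E(\rho_k)^{-1}(q-b_{\rho_k}p)(z+\rho_k\,\cdot,\rho_k\,\cdot).
$$
By \eqref{eq:p3} and \eqref{eq:dyad},
$$
\|w_k\|_{Q_{2^j}}\le C\sum_{l=0}^j2^{l\beta}2^{(j-l)(\gamma+\alpha)}\le C2^{j\beta}.
$$
By $(*)$ and Lemma~\ref{L:comp}, a subsequence of $(w_k)$ converges to a multiple of $W_\nu$.
However, the distance in $L^\infty(Q_1)$ from $w_k$ to the multiples of $p(z+\rho_k\,\cdot,\rho_k\,\cdot)$ equals $1$.
This contradicts \eqref{eq:p1}. Hence $E(\rho)\le C\rho^\beta$.
Summing \eqref{eq:dyad} with the help of \eqref{eq:p3}, we obtain \eqref{eq:camp} with $b=\lim_jb_{2^{-j}}$.

\emph{Step 3.} We apply Step 2 with $p=\partial_{x_n}v_k$, $q=\partial_{\xi_i}v_k$ and $\beta=\gamma+2\alpha_1$.
The numbers $b_k$ in $(*)$ are bounded by \eqref{eq:p2}.
Thus $(*)$ holds by Step 1, with the rescaled sets $\{v_k^b=0\}$ as $\Lambda_k$.
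We obtain numbers $b^i(z)$ satisfying \eqref{eq:camp}.
Comparing the estimates at two points $z$ and $z'$ in $Q_{|z-z'|}(z)$ and using \eqref{eq:p3}, we find
$$
|b^i(z)-b^i(z')|\le C|z-z'|^{\alpha_1}.
$$

Now fix $k$ and $z$, and let $\rho\to0$. The left-hand side of \eqref{eq:unif} is then a good sequence.
By Lemma~\ref{L:blow} and \eqref{eq:mono}, it has a limit $c'U_{\nu(z)}$, and $\nu(z)\to\nu$ uniformly as $k\to\infty$.
Applying \eqref{eq:mono} to this new sequence, we see that $\Gamma_k$ is differentiable at $z$ with normal $\nu(z)$.
Since $\rho^\beta=o(\|p\|_\rho)$, \eqref{eq:camp} gives $\partial_{\xi_i}U_{\nu(z)}=b^i(z)\partial_{x_n}U_{\nu(z)}$.
This means that $\partial_{\xi_i}g_k=-b^i$.
Hence $g_k$ is bounded in $C^{1,\alpha_1}$, and $|\gamma(z)-\gamma|\le\alpha$ for large $k$.

\emph{Step 4.} We apply Step 2 with $p=W_{\nu(z)}(\cdot-z,\cdot)$, $q=\partial_{x_n}v_k$ and $\beta=\gamma+4\alpha$.
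Condition \eqref{eq:p1} holds because $\nu(z)\to\nu$. We check $(*)$, where now $|b_k|\le C\rho_k^{-2\alpha}$.

The contribution of $q$ to $F_k$ tends to zero in $C^2_{\rm loc}$.
That of $p$ is $O(\rho_k^{1-7\alpha})\,\partial_tW_{\nu(z)}$, and $|\partial_tW_{\nu(z)}|\le Cy^{\gamma(z)-1}$.
Hence $({\rm H_1})$ holds. For $\Lambda_k$ we take the rescaling of
$$
\{z':\nu(z)\cdot(z'-z)\le C|z'-z|^{1+\alpha_1}\}.
$$
By Step 3, $Bp=Bq=0$ outside this set if $C$ is large.
Let $z'$ be a point of this set with $|z'-z|=O(\rho_k)$.
Then either $v_k^b(z')=0$, or $z'$ is at distance $O(\rho_k^{1+\alpha_1})$ from $\Gamma_k$. By Step 1,
$$
|q^b(z')|+|b_kp^b(z')|=O\big(\rho_k^{(1+\alpha_1)(\gamma-\alpha)-2\alpha}\big)=o(\rho_k^\beta).
$$
Hence $({\rm H_2})$ holds, and \eqref{eq:camp} gives \eqref{eq:E1}.
Estimate \eqref{eq:E2} follows from \eqref{eq:E1} and \eqref{eq:p2}.

Since $\|q\|_\rho\ge c\rho^{\gamma+\alpha}$, estimate \eqref{eq:camp} with a small fixed $\rho$ shows that $|b|\ge c$.
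The sign of $b$ is positive because $q^b\ge0$.
Finally, let $z'\in\Gamma_k$ and let $\rho:=|z-z'|$ be small. By Step 3,
$$
W_{\nu(z')}(z-z',\rho)=W_{\nu(z)}(0,\rho)\big(1+O(\rho^{\alpha_1}|\log\rho|)\big).
$$
We evaluate \eqref{eq:camp} for both centres at the point $(z,\rho)$
and obtain $|b(z)-b(z')|\le C\rho^\alpha$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T:FB}}
In this section $v\in\mathcal S$ and $f\in C^\infty$.
The particular radii in Section~4 play no role, so it suffices to consider free boundary points in $D_{1/2}$.
We begin with three lemmata.

\begin{lemma}
\label{L:C1a}
Theorem~{\rm\ref{T:FB}} holds with $g\in C^{1,\alpha}$ in place of $g\in C^\infty$.
\end{lemma}

\begin{proof}
Let $z\in\Greg\cap D_{1/2}$ and $1<\mu<\kappa(z)$. We first show that $M(z,r)=O(r^\mu)$.
Otherwise there are $r_k\to0$ which maximize $r^{-\mu}M(z,r)$ over $r\ge r_k$, with maxima tending to infinity.
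They define a good sequence whose traces converge to zero. This contradicts Lemma~\ref{L:blow}.

Take $1<\mu_1<\kappa(z)<\mu_2<2$. Then $M(z,r)=o(r^{\mu_1})$, while $r^{-\mu_2}M(z,r)$ is unbounded.
Let $r_k$ maximize $M(z,r)/(r^{\mu_2}+k^{-1}r^{\mu_1})$ over $r>0$.
The maxima tend to infinity, so $r_k\to0$. Furthermore,
$$
M(z,Rr_k)\le\max\{R^{\mu_1},R^{\mu_2}\}M(z,r_k),\qquad R>0.
$$
Hence $(v_{z,r_k})$ is a good sequence, and none of its limits is $c((-t)_+-y)$.
We apply Proposition~\ref{P:exp} to a subsequence, fix a large $k$ and scale back.
Integrating \eqref{eq:E1} with respect to $x_n$ on $y=0$, we obtain \eqref{eq:exp} with the exponent $1+\gamma(z')$
at every nearby $z'\in\Gamma$. Therefore $\kappa(z')=1+\gamma(z')\in(1,2)$.
This proves \eqref{eq:law} and shows that $\Greg$ is open.
\end{proof}

\begin{lemma}
\label{L:corr}
Let $\lambda\ge0$ be a smooth function on $\R^{n+1}$ which is bounded together with its derivatives.
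Let $\phi\in C_c^\infty(\R^{n+1})$ satisfy $|\phi|\le A\lambda$.
Then there is $\Theta\in C^\infty(\{y\ge0\})$ such that $L_1\Theta=0$, $B\Theta+\lambda\Theta^b=\phi$ and $|\Theta|\le A$.
\end{lemma}

\begin{proof}
Let $H[\phi]$ be the solution of $L_1H=0$, $H^b=\phi$, given by the parabolic Poisson integral. As in \cite{IKK}, set
$$
S[\phi](x,t,y):=\int_0^\infty H[\phi](x,t-\tau,y+\tau)\,d\tau.
$$
For data which vanish when $t\le T_0$, we have $L_1S[\phi]=0$, $BS[\phi]=\phi$ and
$$
\|S[\phi]\|_{\{t\le T\}}\le\int_{T_0}^T\|\phi\|_{\{t\le\tau\}}\,d\tau.
$$
Moreover, $S$ commutes with $z$-derivatives.
Thus the Volterra equation $\Theta=S[\phi-\lambda\Theta^b]$ is solved by successive approximation,
with convergence of all $z$-derivatives uniformly on $\{t\le T\}$ for every $T$.
Smoothness in $y$ follows from the heat equation.
Since $B(\pm\Theta)\le0$ wherever $\pm\Theta^b>A$, Lemma~\ref{L:max} gives $|\Theta|\le A$.
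\end{proof}

In the next lemma $h\in(0,1)$, and $G$ is a smooth function of $\xi$ such that
\begin{equation}
\label{eq:G}
|D^mG|\le C_mh^{1-m},\qquad m\ge1.
\end{equation}
We use the coordinates $(\xi,s,y)$, where from now on in this section $s:=x_n-G(\xi)$.
The derivatives $\partial_\xi^j$ are taken with $s$ and $y$ fixed.
Set $O_\ell:=\{|\xi|<\ell,\ |s|<\ell,\ 0\le y<\ell\}$.

\begin{lemma}
\label{L:tang}
Let $\lambda=\lambda(s)\ge0$ be smooth. Assume that $w\in C^\infty(O_\ell)$ satisfies
$$
L_1w=F,\qquad Bw+\lambda w^b=0,\qquad|w|\le C_0,\qquad|\partial_\xi^jF|\le C_{|j|}h^{-|j|}
$$
for all multi-indices $j$. Then
$\|\partial_\xi^jw^b\|_{L^2(O_{\ell/2}\cap\{y=0\})}\le C_j'h^{-|j|}$,
where $C_j'$ is independent of $h$ and $\lambda$.
\end{lemma}

\begin{proof}
We denote by $\int$ and $\int_b$ the integrals over $y>0$ and over $y=0$, both including $t$.
We write $\nabla:=\nabla_{x',s,y}$ and
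$$
(w,\phi):=\int w\phi+\int_bw\phi,\qquad
\|\phi\|_*^2:=(\phi,\phi)+\int|\nabla\phi|^2+\int_b\lambda\phi^2.
$$
If $\phi\in C_c^\infty(O_\ell)$ and $\partial$ is a derivative in $x'$ or $s$, then
\begin{equation}
\label{eq:null}
\int_b\phi\,\partial w=\int(\partial_yw\,\partial\phi-\partial w\,\partial_y\phi).
\end{equation}
In the new coordinates the time derivative becomes $\partial_t-G_t\partial_s$.
We transform the boundary term containing $G_t\partial_sw$ by \eqref{eq:null}, using that $G_t$ depends only on $\xi$.
The weak form of the problem becomes
\begin{equation}
\label{eq:weak}
(\partial_tw,\phi)+\mathfrak a(w,\phi)=\int F\phi,\qquad
\mathfrak a(w,\phi):=\int(\mathcal A\nabla w\cdot\nabla\phi-G_t\,\partial_sw\,\phi)+\int_b\lambda w\phi.
\end{equation}
Here $\mathcal A=\mathcal A(\xi)$ and $|\partial_\xi^j\mathcal A|\le Ch^{-|j|}$.
The symmetric part of $\mathcal A$ is uniformly positive definite,
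because the contribution of \eqref{eq:null} is antisymmetric.

We prove by induction on $m=|j|$ that the norm $\|\partial_\xi^jw\|_*$,
taken over any $O_{\ell'}$ with $\ell'<\ell$, is at most $Ch^{-m}$.
Let $\zeta\in C_c^\infty(O_\ell)$ be a cut-off function and $W:=\partial_\xi^jw$.
We differentiate \eqref{eq:weak}. Since $\lambda$ is independent of $\xi$, the induction hypothesis gives
\begin{equation}
\label{eq:weak2}
|(\partial_tW,\phi)+\mathfrak a(W,\phi)|\le Ch^{-m}\|\phi\|_*\quad\text{if }\operatorname{supp}\phi\subset\operatorname{supp}\zeta.
\end{equation}
Set $X:=\|\zeta^2W\|_*$ and $Y:=(W,\zeta^2W)^{1/2}$. Taking $\phi=\zeta^4W$, we obtain
\begin{equation}
\label{eq:XY}
X^2\le C(Y^2+h^{-m}X).
\end{equation}
If $m=0$, then $Y\le C$. If $m\ge1$, we write $W=\partial_{\xi_i}W'$ and claim that $Y^2\le Ch^{-m}X$.
For $\xi_i=t$ this follows from \eqref{eq:weak2} for $W'$ with $\phi=\zeta^2W$.
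For a spatial variable it follows from \eqref{eq:null} for $W'$ with $\phi=\zeta^2W$ and the Cauchy--Schwarz inequality.
In all cases \eqref{eq:XY} gives $X\le Ch^{-m}$, and the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:FB}]
We work in a neighbourhood given by Lemma~\ref{L:C1a} in which $\kappa\ge\kappa_*>1$. Set
$$
\delta:=\alpha/4,\qquad\delta':=\delta(\kappa_*-1)/2.
$$
It suffices to prove the following claim, since $\delta'$ does not depend on $\sigma$.
\emph{If $g\in C^\sigma_{\rm loc}$ for a noninteger $\sigma\ge1+\alpha$,
then $g\in C^{\sigma'}_{\rm loc}$ for every noninteger $\sigma'<\sigma+\delta'$.}

Fix a point of the graph and move it to the origin.
Choose a neighbourhood $\mathcal N$ of the origin so small that
\begin{equation}
\label{eq:osc}
\sigma(\kappa-\kappa_-)\le\delta'\quad\text{in }\mathcal N,\qquad\text{where }\kappa_-:=\inf_{\mathcal N}\kappa.
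\end{equation}
We modify $g$ outside $\mathcal N$ so that it belongs to $C_c^\sigma(\R^n)$.
Constants may now depend on $\sigma$ and $\mathcal N$, but not on the small parameter $h$.

\emph{Step 1.} We approximate $v$ by a solution of a linear problem.
Let $G$ be the mollification of $g$ at scale $h$ by a kernel in $C_c^\infty$
whose moments of orders $1,\dots,\lfloor\sigma\rfloor$ vanish.
Then \eqref{eq:G} holds, and $|g-G|\le d/2$ with $d:=Ch^\sigma$.
Let $\bar v$ be a mollification of $v$ in $z$ by a nonnegative kernel, at a scale so small that
$|\bar v-v|\le d^2$ and $B\bar v=0$ for $s\ge d$ in $\mathcal N$.
By the equation, $\bar v$ is smooth up to $y=0$. By Theorem~\ref{T:reg}~(i), $|B\bar v|\le C$.

Choose a smooth $\lambda(s)\ge0$ with $\lambda=d^{-2}$ for $s\le d$ and $\lambda=0$ for $s\ge2d$.
By \eqref{eq:exp} we have $\bar v^b\le Cd^{\kappa_-}$ for $s\le2d$. Therefore
$$
|B\bar v+\lambda\bar v^b|\le Cd^{\kappa_-}\lambda\quad\text{in }\mathcal N.
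$$
Fix a cut-off function $\chi\in C_c^\infty(\mathcal N)$ equal to $1$ near the origin.
We apply Lemma~\ref{L:corr} to $\phi=\chi(B\bar v+\lambda\bar v^b)$ and set $w:=\bar v-\Theta$.
Then $w$ satisfies the assumptions of Lemma~\ref{L:tang} with some $\ell$ independent of $h$, and
\begin{equation}
\label{eq:close}
|w-v|\le Cd^{\kappa_-}.
\end{equation}

\emph{Step 2.} We recover $g$ from an average of $v^b$. Let $r:=h^{\sigma-\delta}$, so that $d<r\le h$ for small $h$. Set
$$
I(\xi):=\int_{-r}^rv^b(\xi,s)\,ds,\qquad J(\xi):=\int_{-r}^rw^b(\xi,s)\,ds.
$$
Lemma~\ref{L:tang} and the Sobolev inequality give $|D^mJ|\le C_mh^{-m-n}$ for $|\xi|<\ell/2$.
By \eqref{eq:close}, $|I-J|\le Crd^{\kappa_-}$.
Let $|\xi_0|<\ell/4$, let $\tau\in\R^n$ satisfy $m|\tau|\le h$,
and let $\delta_\tau^m$ denote the $m$-th difference at $\xi_0$ with step $\tau$. Then
\begin{equation}
\label{eq:dI}
|\delta_\tau^mI|\le Crd^{\kappa_-}+C(|\tau|/h)^mh^{-n},\qquad|\delta_\tau^mG|\le C(|\tau|/h)^m.
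\end{equation}

On the other hand, \eqref{eq:exp} gives
$$
I=\frac a{\kappa+1}\,(r+G-g)^{\kappa+1}\big(1+O(r^\alpha)\big).
$$
Put $a_0:=a(\xi_0)$ and $\kappa_0:=\kappa(\xi_0)$.
For $|\xi-\xi_0|\le h$, replacing $a$ and $\kappa$ by $a_0$ and $\kappa_0$ causes a relative error $O(h^\alpha|\log h|)$.
Since $|G-g|/r\le Ch^\delta$ and $\alpha=4\delta$, Taylor's formula yields
\begin{equation}
\label{eq:lin}
I(\xi)=\frac{a_0r^{\kappa_0+1}}{\kappa_0+1}+a_0r^{\kappa_0}\big(G(\xi)-g(\xi)\big)+O(r^{\kappa_0+1}h^{2\delta}).
\end{equation}
We apply $\delta_\tau^m$ to \eqref{eq:lin}. By \eqref{eq:dI},
$$
|\delta_\tau^mg|\le Crh^{2\delta}+Cr^{1-\kappa_0}d^{\kappa_-}+C(|\tau|/h)^mh^{-n-2\sigma}.
$$
The first term equals $Ch^{\sigma+\delta}$. By \eqref{eq:osc}, the second term is
$$
Ch^{\sigma+\delta(\kappa_0-1)-\sigma(\kappa_0-\kappa_-)}\le Ch^{\sigma+\delta'}.
$$
Given $\eta\in(0,1)$, we fix $m$ with $m\eta>n+3\sigma+1$. For small $|\tau|$ we take $h=|\tau|^{1-\eta}$ and obtain
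$$
|\delta_\tau^mg(\xi_0)|\le C|\tau|^{(1-\eta)(\sigma+\delta')},\qquad|\xi_0|<\ell/4.
$$
A continuous function whose $m$-th differences are uniformly $O(|\tau|^{\sigma'})$,
with a noninteger $\sigma'<m$, belongs to $C^{\sigma'}_{\rm loc}$ (see \cite{Tr}).
Since $\eta$ is arbitrary, the claim follows. This proves Theorem~\ref{T:FB}.
\end{proof}

\section{Proof of Theorem~\ref{T:reg}~(ii)}
\begin{lemma}
\label{L:32}
There is $C=C(n)$ with the following property. If $v\in\mathcal S$ and $v^b$ is nondecreasing in $t$,
then $M(z,r)\le Cr^{3/2}$ for $z\in\Gamma\cap D_{1/2}$ and $r>0$.
\end{lemma}

\begin{proof}
Otherwise there are $v^k$, $z_k$ and $\rho_k$ such that $M(z_k,\rho_k)=N_k^2\rho_k^{3/2}$ with $N_k\to\infty$.
Let $r_k\ge\rho_k$ be the largest $r$ with $M(z_k,r)\ge N_kr^{3/2}$.
Then $r_k\to0$, $M(z_k,r_k)=N_kr_k^{3/2}$, and $(v^k,z_k,r_k)$ is $(\frac32,1)$-good.
The monotonicity excludes the limit $c((-t)_+-y)$ in Lemma~\ref{L:blow}.
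Thus Proposition~\ref{P:exp} applies to a subsequence.
The monotonicity also shows that the time component of the normal $\nu(0)$ of $\Gamma_k$ is nonnegative,
that is, $\gamma(0)\ge1/2$. By \eqref{eq:E2},
$$
N_k^2\rho_k^{3/2}=M(z_k,\rho_k)\le C(\rho_k/r_k)^{3/2}M(z_k,r_k)=CN_k\rho_k^{3/2}.
$$
This is impossible for large $k$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:reg}~(ii)]
By Lemma~\ref{L:32} and semiconvexity, $|\nabla_zv|\le Cr^{1/2}$ in $Q_r(z)$ for $z\in\Gamma\cap D_{1/2}$ and $r\le1/10$.
In particular, $\nabla_zv^b=0$ on $\{v^b=0\}\cap D_{1/2}$.
Let $z\in D_{2/5}$, $v^b(z)>0$ and $d:=\min\{\operatorname{dist}(z,\Gamma),1/20\}$.
Then $|\nabla_zv|\le Cd^{1/2}$ in $Q_d(z)$.
Lemma~\ref{L:int}, rescaled and applied to difference quotients, gives $[\nabla_zv^b]_{C^{1/2}(D_{d/2}(z))}\le C$.
These estimates together imply $\|v^b\|_{C^{1,1/2}(D_{2/5})}\le C$.

We apply the boundary H\"older estimates for the Dirichlet problem for the heat equation (see \cite[Chapter~IV]{Li})
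to $v$ and to its difference quotients in $z$.
They show that $\nabla_{z,y}v$ is continuous in $Q_{1/3}$ and uniformly of class $C^{1/2}$ in $(x,y)$.
It remains to consider the variable $t$. For small $\tau>0$, the function
$$
\tau^{-1/2}\big(\nabla_zv(x,t+\tau,y)-\nabla_zv(x,t,y)\big)
$$
is bounded by a constant $C_0$ on $y=0$ and by $Cy^{-4}$ for $y>0$.
We apply Lemma~\ref{L:domar} to $\pm$ its components minus $C_0$, and see that it is bounded.
Finally,
$$
\partial_yv(z,y)=\tau^{-1}\big(v(z,y+\tau)-v(z,y)\big)+O(\tau^{1/2}),
$$
and the $t$-derivative of the first term on the right is $O(\tau^{-1/2})$.
Hence $\partial_yv$ changes by $O(\tau^{1/2})$ over a time interval of length $\tau$. The proof is complete.
\end{proof}

\section{Optimality of the estimates}
\begin{lemma}
\label{L:angle}
Let $\lambda\in\R$, let $l\ge0$ be an integer, and let $F\in C^\infty([0,\pi])$.
In the notation of Section~{\rm3}, the problem
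$$
\Delta w=\varrho^{\lambda-2}(\log\varrho)^lF(\theta),\qquad w^b=0\ \text{ for }s<0,\qquad Bw=0\ \text{ for }s>0,
$$
has a solution which is a finite sum of terms $\varrho^\lambda(\log\varrho)^i\phi_i(\theta)$ with smooth $\phi_i$.
\end{lemma}

\begin{proof}
For $\mu\in\mathbb C$ with $V\sin\mu\pi+\cos\mu\pi\ne0$, the problem
$\phi''+\mu^2\phi=F$, $\phi(\pi)=0$, $\phi'(0)=V\mu\phi(0)$ has a unique solution $\phi_\mu$.
It depends meromorphically on $\mu$.
We take for $w$ the residue of $l!\,(\mu-\lambda)^{-l-1}\varrho^\mu\phi_\mu(\theta)$ at $\mu=\lambda$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:ex}]
The function
$$
u=-t-y-\frac{y^2}2+\int_0^{t_+}\operatorname{erfc}\Big(\frac y{2\sqrt\tau}\Big)\,d\tau
$$
satisfies $L_1u=0$ and $u^b=(-t)_+$.
Furthermore, $Bu=0$ for $t<0$ and $Bu=1+2\sqrt{t/\pi}$ for $t>0$. This proves the first assertion.

Let $\nu=(e_n,V)$ and $u_0:=U_\nu$.
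By Lemma~\ref{L:angle} we find successively functions $u_j(s,y)$, $j\ge1$,
which solve $\Delta u_j=V\partial_su_{j-1}$ with the boundary conditions of that lemma.
Each $u_j$ is a finite sum of terms $\varrho^{1+\gamma+j}(\log\varrho)^i\phi_{ij}(\theta)$.
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and set
$$
u:=u_0+\sum_{j\ge1}\chi\big(\varrho\,{\rm e}^{V\theta}/\delta_j\big)u_j.
$$
Given $c>0$, we choose $\delta_j\to0$ so fast that the derivatives of order $m\le j$ of the $j$-th term
are bounded by $c2^{-j}\varrho^{\gamma+j-m+1/2}$.
Then $f:=L_1u=V\partial_su-\Delta u$ is smooth for $\varrho>0$,
and all its derivatives vanish to infinite order at $\varrho=0$. Hence $f\in C^\infty(\{y\ge0\})$.

Since $B(\varrho\,{\rm e}^{V\theta})=0$ for $s>0$, we have $Bu=0$ for $s>0$, and clearly $u^b=0$ for $s\le0$.
If $c$ is small, the term $u_0$ determines the signs in $D_1$: $u^b>0$ for $s>0$ and $Bu>0$ for $s<0$.
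Thus $u$ is a solution of \eqref{eq:P}, its free boundary is $D_1\cap\{s=0\}$, and $\kappa\equiv1+\gamma$.
\end{proof}

\end{document}
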